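\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,mathrsfs,esint,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Interfaces of sign-changing solutions]{Smoothness of the interface for sign-changing solutions of the porous medium and fast diffusion equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the interface across which a solution of $u_t=\Delta(|u|^{m-1}u)$ changes sign, in any dimension and for any $m>0$. If $|u|^{m-1}u$ is close to a nonconstant affine function, we prove that the interface is $C^\infty$ in space and time, and we find the optimal regularity of the solution across it. Without any flatness assumption, we prove that the whole flux between the two phases passes through a relatively open part of the nodal set which is a $C^\infty$ hypersurface. The second result holds for all locally bounded weak solutions if $m>1$, and for strong solutions if $m<1$.
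\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting}
Let $d\ge1$, $m\in(0,\infty)$, and let $\cO\subset\bR\times\bR^d$ be open. We consider solutions, of either sign, of
\begin{equation}\label{pme}
u_t=\Delta(|u|^{m-1}u)\quad\text{in }\cO .
\end{equation}
This is the porous medium equation if $m>1$ and the fast diffusion equation if $m<1$. With
\[
q=1/m,\qquad v=|u|^{m-1}u,\qquad \beta(s)=|s|^{q-1}s,
\]
it becomes
\begin{equation}\label{eq}
\partial_t\beta(v)=\Delta v\quad\text{in }\cO .
\end{equation}
The class of solutions is invariant under translations, spatial rotations, and the scalings
\begin{equation}\label{scal}
v\mapsto M^{-1}v(M^{q-1}r^2t,rx),\qquad M,r>0 .
\end{equation}

For $m\ne1$, uniform parabolicity fails exactly on the nodal set $\{v=0\}$. This set is a two-phase free boundary on which $u^+$ and $u^-$ annihilate each other. The general theory gives only H\"older continuity of $v$ there, so the implicit function theorem does not apply.

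The purpose of this paper is to prove that the interface is smooth. Theorem \ref{thm1} shows that flat interfaces are $C^\infty$ and that $v$ has $1+1/m$ derivatives across them, which is optimal. Theorem \ref{thm2} needs no flatness. It gives the identity
\[
\Delta|v|-\partial_t|u|=2|Dv|\,d\cH^{d-1}\,dt\big|_{\Gamma},
\]
where $\Gamma$ is a relatively open part of the nodal set and a $C^\infty$ hypersurface. Thus the two phases do not interact through the rest of the nodal set.

\subsection{Related literature}
The free boundary of nonnegative solutions with $m>1$ has a well developed theory. Lipschitz and $C^{1,\alpha}$ regularity were obtained in \cite{CVW,CW}, and smoothness in \cite{DH,Koch}. Kienzler, Koch, and V\'azquez \cite{KKV} proved that flat fronts are smooth, and their local cone conjecture was recently settled in \cite{LWZ}. These works concern fronts at which $v$ vanishes to order $m/(m-1)$ and the flux is zero. At the interfaces studied here $v$ vanishes to first order, and the linearized equation is different.

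First order vanishing also occurs for nonnegative solutions of the Dirichlet problem. Optimal boundary regularity in that setting is the subject of \cite{JX,JRX,JTXZ}. There the set on which the equation degenerates is fixed and smooth by assumption, whereas here it is unknown and moves.

For sign-changing solutions, continuity is proved in \cite{DiB,Sacks,Liao}; see \cite{V} for the general theory. The results on the interface that we know are one-dimensional. Bertsch and Hilhorst \cite{BH} studied it for monotone data, and Sakaguchi \cite{Sak} removed the monotonicity assumption and obtained $C^1$ regularity for large times. To our knowledge, smoothness was open even for $d=1$, and no regularity of the interface was known for $d\ge2$. For a uniformly parabolic two-phase problem, smoothness of flat interfaces was proved by Kriventsov and Soria-Carro \cite{KS}.

\subsection{Ideas of the proof}
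Linearizing \eqref{eq} at the solution $x_d$ gives
\begin{equation}\label{lin0}
q|x_d|^{q-1}w_t=\Delta w .
\end{equation}
This is a two-sided version of the equations of Dong, Phan, and Tran \cite{DPT}, with their exponent $\alpha=1-q$. Their theorems concern the Dirichlet problem on a half space with $\alpha\in(0,2)$ and do not apply here, but their method does. Derivatives in $t$ and $x'$ solve the same equation and are controlled by energy estimates. The normal flux is then recovered by integrating an ordinary differential equation in $x_d$. Away from $\{x_d=0\}$, one rescales cylinders adapted to the weight and uses nondegenerate theory.

We use this method twice. First, it gives the decay estimate needed for an improvement of flatness in the style of Savin \cite{Savin} and De Silva \cite{DS}. A barrier in a thin strip replaces the usual Harnack inequality. Second, after a hodograph transform (cf.\ \cite{KN}), the level sets $x_d=h(t,x',y)$ of $v$ satisfy
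\begin{equation}\label{hod}
\beta'(y)h_t=\Delta_{x'}h-D_y\Big(\frac{1+|D_{x'}h|^2}{D_yh}\Big).
\end{equation}
This equation is in divergence form, and its weight depends neither on the solution nor on $(t,x')$. The same method therefore gives all derivatives in $t$ and $x'$, and then the exact regularity in $y$.

Theorem \ref{thm2} follows from Theorem \ref{thm1} by a stopping time argument on intrinsic cylinders, in the spirit of \cite{KL}. On a stopping cylinder, either $u_t$ is large or $v$ is close to a nonzero harmonic function. In the second case the cylinder contains a definite amount of smooth interface. Harmonic blow-ups are used in a related way for two-phase harmonic measure in \cite{KPT}.

\subsection*{Organization of the paper}
Section \ref{sec2} contains the definitions and the main results, and Section \ref{sec3} some preliminary lemmas. Section \ref{sec4} treats linear equations with the weight in \eqref{lin0}. The main results are proved in Section \ref{sec5}.

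\section{Weak solutions and main results}\label{sec2}

\subsection{Function spaces and weak solutions}
We write $z=(t,x)$, $x=(x',x_d)$, and $D$ for the spatial gradient. If $s=k+\vartheta$ with an integer $k\ge0$ and $\vartheta\in(0,1]$, then $\sC^s$ denotes $C^{k,\vartheta}$ with respect to the Euclidean distance in $(t,x)$. A \emph{tangential derivative} is an operator $\partial_t^jD_{x'}^k$. Unless stated otherwise, $N$ denotes positive constants depending only on $d$ and $q$.

\begin{definition}
A continuous function $v$ on $\cO$ with $Dv\in L_{2,\mathrm{loc}}(\cO)$ is a \emph{weak solution} if \eqref{eq} holds in distributions. Weak subsolutions and supersolutions are defined with $\le$ and $\ge$ in \eqref{eq}. We always write $u=\beta(v)$, and we call a weak solution \emph{strong} if $u_t\in L_{1,\mathrm{loc}}(\cO)$.
\end{definition}

For locally bounded solutions, the continuity requirement is no restriction \cite{DiB,Sacks,Liao}.

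\subsection{Cylinders, regular points, and the flux measure}
The scaling \eqref{scal} with $M=r$ preserves gradients. The corresponding cylinders are
\[
Q_r(z_0)=(t_0-r^{q+1},t_0]\times B_r(x_0),\qquad Q_r=Q_r(0).
\]
A weak solution in $Q_r(z_0)$ is understood to be continuous up to the time $t_0$.

A nodal point $z_0$ is \emph{regular} if $v$ is $C^1$ near $z_0$ and $Dv(z_0)\ne0$. The set $\Gamma$ of regular points is relatively open in $\{v=0\}$. We write $\Gamma_t$ for its time slices. The \emph{flux measure} is
\[
\mu=\Delta v^+-\partial_tu^+=\Delta v^--\partial_tu^- .
\]
By Lemma \ref{kato} below, it is a nonnegative Radon measure, and it is supported in $\{v=0\}$. Near a regular point, integrating by parts over $\{v>\delta\}$ and letting $\delta\to0$ gives
\begin{equation}\label{mureg}
\mu|_\Gamma=|Dv|\,d\cH^{d-1}|_{\Gamma_t}\,dt .
\end{equation}

\subsection{Main results}

\begin{theorem}\label{thm1}
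For every $d\ge1$ and $q>0$ there is $\varepsilon_0=\varepsilon_0(d,q)>0$ with the following property. Let $v$ be a weak solution in $Q_1$ such that
\[
|v-x_d|\le\varepsilon\le\varepsilon_0\quad\text{in }Q_1 .
\]
\begin{enumerate}
\item[(i)] We have $v\in C^1(Q_{1/2})$ and $|Dv-e_d|\le N\varepsilon$ in $Q_{1/2}$.
\item[(ii)] In $Q_{1/2}$ the nodal set is a graph $\{x_d=g(t,x')\}$, where $g\in C^\infty$ and $|\partial_t^jD_{x'}^kg|\le N(d,q,j,k)\varepsilon$ for all $j,k$.
\item[(iii)] We have $\|v\|_{\sC^{1+q}(Q_{1/2})}\le N$. If $q$ is an odd integer, then $v\in C^\infty(Q_{1/2})$.
\end{enumerate}
\end{theorem}

The second theorem concerns arbitrary solutions.

\begin{theorem}\label{thm2}
Let $v$ be a weak solution in $\cO$. If $m<1$, assume that it is strong. Then $\Gamma$ is a $C^\infty$ hypersurface and
\[
\mu(\cO\setminus\Gamma)=0 .
\]
Consequently, $v^+$ and $v^-$ are both weak solutions in $\cO\setminus\overline\Gamma$. If $m<1$, then $\overline\Gamma$ contains every nodal point $(t_0,x_0)$ such that $v(t_0,\cdot)$ does not vanish identically near $x_0$.
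\end{theorem}

\begin{corollary}\label{cor}
Let $(m-1)k_1+2k_2=1$ and let $G\subset\bR^d$ be open. Let $v$ be a weak solution in an open set containing $\{(t,t^{k_2}\xi):t>1,\ \xi\in G\}$. Suppose that
\[
t^{mk_1}v(t,t^{k_2}\xi)\to\Phi(\xi)\quad\text{locally uniformly in $G$ as }t\to\infty,
\]
where $\Phi\in C^1(G)$ and $D\Phi\neq0$ on $\{\Phi=0\}$. Then for each compact $K\subset G$ and all large $t$, every nodal point $(t,x)$ with $t^{-k_2}x\in K$ is regular.
\end{corollary}

The corollary covers convergence to separable solutions, and to the one-dimensional dipole solution near its change of sign; see \cite{KV} for the latter convergence.

\begin{remark}
The exponent $1+q$ is optimal. Let $V'=1-c\beta(V)$ and $V(0)=0$, with $c>0$ small. Then $V(x_d-ct)$ satisfies the hypotheses of Theorem \ref{thm1}. If $V\in\sC^s$ with $s>1+q$, then $\beta=c^{-1}(1-V')\circ V^{-1}\in\sC^{s-1}$ near $0$. This is false unless $q$ is an odd integer.
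\end{remark}

\begin{remark}
For $m>1$, no regularity can be expected of the rest of the nodal set. Let $E\subset\bR^d$ be any nonempty closed set. Take initial data with $|u_0|=\min\{1,\operatorname{dist}(\cdot,E)\}^{2/(m-1)}$ and an arbitrary sign on each component of $\bR^d\setminus E$. By the waiting time phenomenon \cite{V}, the nodal set equals $E$ for a positive time.
\end{remark}

\begin{remark}
For $m<1$, bounded energy solutions of the Cauchy problem and of the homogeneous Dirichlet and Neumann problems are strong for $t>0$. Indeed, \eqref{steklov} below then holds with $\eta=\eta(t)$, and $|\delta_su|\le C|\delta_sv|$, so that $u_t\in L_{2,\mathrm{loc}}$. We do not know whether every local weak solution is strong when $m<1$.
\end{remark}

\section{Preliminary analysis}\label{sec3}

We use three known facts.
\begin{enumerate}
\item[(F1)] A uniformly bounded family of weak solutions in an open set is locally equicontinuous \cite{DiB,Sacks,Liao}.
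\item[(F2)] Weak solutions are smooth in $\{v\ne0\}$. Suppose that $K^{-1}\le|v|\le K$ in $Q_r(z_0)$ and that $\ell=\ell(x)$ is affine. Then $\beta'(v)(v-\ell)_t=\Delta(v-\ell)$, and each derivative of $v-\ell$ is bounded in $Q_{r/2}(z_0)$ by $N\sup_{Q_r(z_0)}|v-\ell|$. Here $N$ also depends on $r$, $K$, and the order of the derivative. This is the classical nondegenerate theory \cite{LSU}.
\item[(F3)] If $q>1$ and a nonnegative weak solution in $(t_1,t_2)\times B$ vanishes at $(t_0,x_0)$, where $B$ is a ball, then it vanishes on $\{t_0\}\times B$. This follows from the expansion of positivity \cite[Chapter 4]{DGV}.
\end{enumerate}

The next lemma is a local form of Otto's contraction principle \cite{Otto}. We include the short proof.

\begin{lemma}\label{kato}
If $v$ is a weak subsolution and $V$ a weak supersolution in $\cO$, then
\[
\partial_t\big(\beta(v)-\beta(V)\big)^+\le\Delta(v-V)^+
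\]
in distributions. In particular, if $v<V$ on the parabolic boundary of a bounded cylinder, then $v\le V$ in that cylinder.
\end{lemma}

\begin{proof}
Let $H(s)=\min\{s^+/\delta,1\}$ and $B(\sigma,\psi)=\int_\psi^\sigma H(s-\psi)\,d\beta(s)$. Since $H$ is nondecreasing,
\[
B(\sigma_1,\psi)-B(\sigma_2,\psi)\le H(\sigma_1-\psi)\big(\beta(\sigma_1)-\beta(\sigma_2)\big).
\]
Let $\psi=\psi(x)\in H^1_{\rm loc}$ be continuous, and let $\varphi\ge0$ be a test function. Test the backward Steklov average of the inequality for $v$ with $H(v-\psi)\varphi$ and pass to the limit. This gives
\[
\int -B(v,\psi)\varphi_t+Dv\cdot D\big(H(v-\psi)\varphi\big)\,dz\le0 .
\]
Take $\varphi=\varphi(t,s,x)$. Use this inequality for $v(t,x)$ with $\psi=V(s,\cdot)$, and for the subsolution $-V(s,x)$ with $\psi=-v(t,\cdot)$. Integrate in the remaining time variable, add, drop the nonnegative term containing $H'$, and let $\delta\to0$. We get
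\[
\int\big(\beta(v(t,x))-\beta(V(s,x))\big)^+(\varphi_t+\varphi_s)+\big(v(t,x)-V(s,x)\big)^+\Delta\varphi\,dx\,dt\,ds\ge0 .
\]
Choosing $\varphi=\zeta(t,x)\rho_n(t-s)$ with a mollifier $\rho_n$ proves the first assertion. For the second, $(v-V)^+$ vanishes near the parabolic boundary. Hence the spatial integral of $(\beta(v)-\beta(V))^+$ is nonincreasing and initially zero.
\end{proof}

The following lemma localizes arguments of B\'enilan--Crandall \cite{BC} and B\'enilan--Gariepy \cite{BG}.

\begin{lemma}\label{strong}
If $m\ge1$, every weak solution is strong.
\end{lemma}

\begin{proof}
The case $m=1$ is classical, so let $q<1$. Constants in this proof depend on $v$. Write $\delta_sv=v(t+s,x)-v(t,x)$, and let $v_s$ be the average of $v$ over $(t,t+s)$. Testing $s^{-1}\delta_su=\Delta v_s$ with $s^{-1}\eta^2\delta_sv$, where $\eta$ is a cutoff function, gives
\begin{equation}\label{steklov}
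\int\frac{\delta_su\,\delta_sv}{s^2}\eta^2\,dz=\int|Dv_s|^2\eta\eta_t-2\eta\frac{\delta_sv}{s}Dv_s\cdot D\eta\,dz .
\end{equation}
Locally $\delta_su\,\delta_sv\ge c(\delta_sv)^2$. Hence $v_t\in L_{2,\rm loc}$.

After a translation in time, suppose that $[0,2T]\times\overline B\subset\cO$ for a ball $B$. For $\lambda\in(1,2)$, the function $\tilde v=\lambda^{1/(1-q)}v(\lambda t,x)$ is a solution by \eqref{scal}. Let $0\le\eta\in C_0^\infty(B)$ and $t\le T$. By Lemma \ref{kato} and the bound on $v_t$,
\[
\int|u-\beta(\tilde v)|(t)\,\eta\,dx\le\int|u-\beta(\tilde v)|(0)\,\eta\,dx+\int_0^T\!\!\int|v-\tilde v|\,|\Delta\eta|\,dz\le C(\lambda-1).
\]
Taking $\lambda=1+s/t$, we obtain $\int|\delta_su|\eta\,dx\le Cs$ for $t\in[T/2,T]$ and small $s$. By Fatou's lemma, the variation of $u(\cdot,x)$ on $[T/2,T]$ is integrable against $\eta\,dx$. For a.e.\ $x$, the function $v(\cdot,x)$ is absolutely continuous, so $u(\cdot,x)=\beta(v(\cdot,x))$ maps null sets to null sets. By the Banach--Zarecki theorem $u(\cdot,x)$ is absolutely continuous, and the lemma follows.
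\end{proof}

Finally, we record how to combine estimates on and off the plane $\{x_d=0\}$.

\begin{lemma}\label{glue}
Let $r\le1$, $\sigma\in(0,1)$, and $C\ge1$. Suppose that for $z,\tilde z\in Q_r$ and $\rho\in(0,1]$,
\begin{alignat*}{2}
|f(z)-f(\tilde z)|&\le K|z-\tilde z|^\sigma&&\quad\text{if }\tilde x_d=0,\\
|f(z)-f(\tilde z)|&\le K\rho^{-C}|z-\tilde z|^\sigma&&\quad\text{if }|x_d|,|\tilde x_d|\ge\rho .
\end{alignat*}
Then the H\"older seminorm of $f$ on $Q_r$ with exponent $\sigma^2/(2C)$ is at most $NK$.
\end{lemma}

\begin{proof}
The first inequality bounds the oscillation of $f$ by $NK$, so we may assume $s=|z-\tilde z|\le1$. Put $\rho=s^{\sigma/(2C)}$. If $|x_d|,|\tilde x_d|\ge\rho$, use the second inequality. Otherwise one of the two points is within $\rho$ of the plane. Comparing both with its projection gives the bound $2K(\rho+s)^\sigma\le4K\rho^\sigma$.
\end{proof}

\section{Linear equations with a weight depending only on $x_d$}\label{sec4}

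Throughout this section,
\[
a=a(x_d)=\beta'(x_d)=q|x_d|^{q-1},\qquad\gamma_0=\min\{1,q\},
\]
and $A$ is a matrix satisfying $A\xi\cdot\xi\ge\nu|\xi|^2$ and $|A|\le\nu^{-1}$. Constants may depend on $\nu$. The weight $a$ is locally integrable. For $\zeta\in\{x_d=0\}$, put
\[
\|w\|_{\zeta,\rho}=\Big(\fint_{Q_\rho(\zeta)}\big(1+a(x_d/\rho)\big)w^2\,dz\Big)^{1/2}.
\]

\subsection{Estimates for homogeneous equations}
The proof of the next lemma follows the method of \cite[Section 4.1]{DPT}. An interpolation inequality takes the place of Hardy's inequality, since $w$ need not vanish on the plane.

\begin{lemma}\label{hom}
Let $A$ be constant. Suppose that $\|w\|_{0,1}<\infty$ and $aw_t=\dv(ADw)$ in $Q_1$ in distributions. Then $w$ and $Dw$ have continuous representatives. Moreover, $\ell(x)=w(0)+Dw(0)\cdot x$ satisfies
\[
|\ell(0)|+|D\ell|\le N\|w\|_{0,1},\qquad\sup_{Q_r}|w-\ell|\le Nr^{1+\gamma_0}\|w\|_{0,1}\quad(0<r\le1/2).
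\]
\end{lemma}

\begin{proof}
Only the symmetric part of $A$ matters. A linear change of $x$ that maps $x_d$ to a multiple of itself, followed by a dilation of $t$, reduces the equation to $aw_t=\Delta w$. Classical estimates apply off the plane. By translation and scaling, it therefore suffices to estimate $w$ in $\cK_{1/2}$ when the equation holds in a backward neighborhood of $\cK_1$, where $\cK_r=(-r,0]\times(-r,r)^d$.

We mollify $w$ in $x'$ and, one-sidedly, in $t$. Every tangential derivative $f$ of $w$ is then a solution, and
\begin{equation}\label{ode}
D_d(D_df)=af_t-\Delta_{x'}f .
\end{equation}
The right-hand side is integrable in $x_d$, so $f$ and $Df$ are bounded. This justifies the computations below, whose constants do not depend on the mollification.

Let $Y(f,r)=\int_{\cK_r}(1+a)f^2\,dz$ and $1/2\le r<R\le1$. Testing with $f\eta^2$ and with $f_t\eta^2$, for a cutoff function $\eta$, gives
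\begin{align}
\int_{\cK_r}|Df|^2\,dz&\le N(R-r)^{-2}Y(f,R),\label{e1}\\
\int_{\cK_r}af_t^2\,dz&\le N(R-r)^{-1}\int_{\cK_R}|Df|\big(|Df|+|f_t|\big)\,dz.\label{e2}
\end{align}
For any function $g$ and $\delta\in(0,1/4)$, we have
\begin{equation}\label{interp}
Y(g,r)\le N\delta\int_{\cK_r}|D_dg|^2\,dz+N\delta^{-q-1}\int_{\cK_r}\min\{1,a\}g^2\,dz .
\end{equation}
Indeed, $1+a\le N\delta^{-q-1}\min\{1,a\}$ where $|x_d|\ge\delta$. Where $|x_d|<\delta$, we use the integrability of $a$ and the one-dimensional bound
\[
g^2\le\frac2\delta\int_\delta^{2\delta}g^2\,dx_d+6\delta\int_{-r}^r|D_dg|^2\,dx_d .
\]

Let $g$ be $f_t$ or $D_if$ with $i<d$. Apply \eqref{interp} with $\delta$ a small multiple of $(R-r)^2$. Estimate the first term by \eqref{e1} for $g$. Estimate the second by $\int|Df|^2$ if $g=D_if$, and by \eqref{e2} and Young's inequality if $g=f_t$. For some $C=C(q)$, this gives
\[
Y(g,r)\le\tfrac12Y(g,R)+N(R-r)^{-C}\int_{\cK_R}|Df|^2\,dz .
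\]
The usual iteration lemma \cite[Lemma V.3.1]{Gi} and \eqref{e1} now yield $Y(g,r)\le N(r,R)Y(f,R)$.

Normalize $Y(w,1)\le1$. By induction, every tangential derivative $f$ and its gradient are bounded in $L_2(\cK_{3/4})$. The Sobolev embedding in $(t,x')$ and in $x_d$ shows that every $f$ is bounded in $\cK_{3/4}$. Then \eqref{ode} gives $|D_d(D_df)|\le N(1+|x_d|^{q-1})$. Hence every $D_df$ is bounded and is $\gamma_0$-H\"older continuous in $x_d$. In particular, $w_t$ is bounded and $Dw\in\sC^{\gamma_0}$. These bounds survive the removal of the mollification. Since $r^{q+1}\le r^{1+\gamma_0}$, the lemma follows.
\end{proof}

\subsection{Equations with H\"older coefficients}
We do not need the sharp H\"older exponent in the next result.

\begin{proposition}\label{schauder}
Let $1/2\le r<R\le1$, $\sigma\in(0,1)$, $\|A\|_{\sC^\sigma(Q_R)}\le\nu^{-1}$, and $F\in\sC^\sigma(Q_R)$. Suppose that $w$ is bounded and continuous, $Dw\in L_2(Q_R)$, and
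\[
aw_t=\dv(ADw+F)\quad\text{in }Q_R .
\]
Then there are $\sigma'=\sigma'(q,\sigma)\in(0,1)$ and $N=N(d,q,\nu,\sigma,r,R)$ such that
\[
\|w\|_{\sC^{\sigma'}(Q_r)}+\|Dw\|_{\sC^{\sigma'}(Q_r)}\le N\big(\|w\|_{L_\infty(Q_R)}+\|F\|_{\sC^\sigma(Q_R)}\big).
\]
\end{proposition}

\begin{proof}
We may assume that $\sigma<\gamma_0$ and that the sum in parentheses equals $1$. Fix $\rho_0\in(0,1)$ such that $Q_{\rho_0}(z)\subset Q_R$ for all $z\in Q_r$.

\medskip\noindent{\bf Step 1: points on the plane.}
Let $\zeta\in Q_r\cap\{x_d=0\}$ and $\rho\le\rho_0$, and let $\ell=\ell(x)$ be affine. Put
\[
f=w-\ell,\qquad E=\rho^{-1}\|f\|_{\zeta,\rho},\qquad S=1+E+|D\ell| .
\]
Then $af_t=\dv(ADf+G)$, where $G=F-F(\zeta)+(A-A(\zeta))D\ell$. We have $|G|\le N\rho^\sigma S$ in $Q_\rho(\zeta)$. The energy inequality bounds the average of $|Df|^2$ over $Q_{\rho/2}(\zeta)$ by $NS^2$.

Let $e$ solve
\[
ae_t=\dv\big(A(\zeta)De+(A-A(\zeta))Df+G\big)\quad\text{in }Q_{\rho/2}(\zeta)
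\]
with zero data on the parabolic boundary. It exists by the Galerkin method, because $H^1_0$ embeds into $L_2(a\,dx)$ by the Sobolev inequality in $x_d$. The same embedding and the energy estimate give $\|e\|_{\zeta,\rho/2}\le N\rho^{1+\sigma}S$.

Apply Lemma \ref{hom}, rescaled, to $f-e$. For $\theta\in(0,1/4]$, we obtain an affine function $\tilde\ell$ with
\begin{align*}
(\theta\rho)^{-1}\|w-\tilde\ell\|_{\zeta,\theta\rho}&\le N_1\theta^{\gamma_0}E+N(\theta)\rho^\sigma S,\\
\rho^{-1}|(\tilde\ell-\ell)(\zeta)|+|D\tilde\ell-D\ell|&\le N_1E+N\rho^\sigma S,
\end{align*}
where $N_1\ge1$. Fix $\theta$ such that $N_1\theta^{\gamma_0}\le\theta^\sigma/2$. Iterate on the radii $\rho_j=\theta^j\rho_0$, starting from $\ell_0=0$. The numbers $T_j=1+2N_1E_j+|D\ell_j|$ satisfy $T_{j+1}\le(1+N\rho_j^\sigma)T_j$, so they are bounded. Hence $E_{j+1}\le\frac12\theta^\sigma E_j+N\rho_j^\sigma$, and so $E_j\le N\rho_j^\sigma$. The $\ell_j$ therefore converge to an affine function $\ell_\zeta$ with
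\begin{equation}\label{camp}
|\ell_\zeta(\zeta)|+|D\ell_\zeta|\le N,\qquad\|w-\ell_\zeta\|_{\zeta,\rho}\le N\rho^{1+\sigma}\quad(\rho\le\rho_0).
\end{equation}
By continuity, $\ell_\zeta(\zeta)=w(\zeta)$. If $\tilde\zeta\in Q_\rho(\zeta)\cap Q_r$ is another point of the plane and $\rho\le\rho_0/2$, then $Q_\rho(\tilde\zeta)\subset Q_{2\rho}(\zeta)$. So \eqref{camp} gives
\begin{equation}\label{camp2}
|w(\zeta)-w(\tilde\zeta)|\le N\rho,\qquad|D\ell_\zeta-D\ell_{\tilde\zeta}|\le N\rho^\sigma .
\end{equation}

\medskip\noindent{\bf Step 2: points off the plane.}
Let $z\in Q_r$ with $0<\rho=|x_d|\le\rho_0/2$, and let $\zeta$ be its projection onto the plane. Rescale $Q_{\rho/2}(z)\subset Q_{2\rho}(\zeta)$ to unit size. The weight becomes smooth and bounded between positive constants. Apply the classical Schauder estimate for divergence form equations \cite{LSU} to $w-\ell_\zeta$ and use \eqref{camp}. We get
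\[
|w(z)-w(\zeta)|\le N\rho,\qquad|Dw(z)-D\ell_\zeta|\le N\rho^\sigma .
\]
The same estimate bounds the $\sC^{\sigma/2}$ norms of $w$ and $Dw$ on $Q_{\rho/4}(z)$ by a fixed negative power of $\rho$. If $|x_d|>\rho_0/2$, the classical estimate applies directly.

Set $Dw(\zeta)=D\ell_\zeta$ on the plane. The bounds of this step and \eqref{camp2} verify the hypotheses of Lemma \ref{glue} for $w$ and for $Dw$. This proves the proposition.
\end{proof}

\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}\label{sec5}

\subsection{Improvement of flatness}
Put $\gamma=\gamma_0/2$.

\begin{lemma}\label{flat}
There are $\theta\in(0,1/2)$ and $\varepsilon_1,N_0>0$, depending only on $d$ and $q$, with the following property. Let $v$ be a weak solution in $Q_1$ with $v(0)=0$. Suppose that $|v-p\cdot x|\le\varepsilon\le\varepsilon_1$ in $Q_1$, where $1/2\le|p|\le2$. Then there is $\tilde p\in\bR^d$ such that
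\[
|\tilde p-p|\le N_0\varepsilon,\qquad|v-\tilde p\cdot x|\le\varepsilon\theta^{1+\gamma}\quad\text{in }Q_\theta .
\]
\end{lemma}

\begin{proof}
The constants $\theta$ and $N_0$ are fixed in Step 3. Suppose that the assertion fails for $v_k$, $p_k$, and $\varepsilon_k\to0$. After a rotation and passage to a subsequence, $p_k=\lambda_ke_d$ and $\lambda_k\to\lambda\in[1/2,2]$. Let $w_k=(v_k-\lambda_kx_d)/\varepsilon_k$, so that $|w_k|\le1$.

\medskip\noindent{\bf Step 1: the limit equation.}
By (F2), a subsequence of $w_k$ converges locally uniformly in $Q_1\setminus\{x_d=0\}$ to a function $w$. We have $\partial_tb_k=\Delta w_k$, where
\[
b_k=\frac{\beta(\lambda_kx_d+\varepsilon_kw_k)-\beta(\lambda_kx_d)}{\varepsilon_k},\qquad|b_k|\le\frac1{\varepsilon_k}\int_{-\varepsilon_k}^{\varepsilon_k}\beta'(\lambda_kx_d+s)\,ds .
\]
The integral of $|b_k|$ over $\{|x_d|<\delta\}$ is thus at most $N(\delta+\varepsilon_k)^q$. It follows that $b_k\to\lambda^{q-1}aw$ in $L_1(Q_1)$, and
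\[
aw_t=\lambda^{1-q}\Delta w\quad\text{in }Q_1 .
\]
By Lemma \ref{hom}, $w$ extends continuously across the plane.

\medskip\noindent{\bf Step 2: uniform convergence in $Q_{1/2}$.}
Let $z_k\in Q_{1/2}$ converge to a point $z_0$ of the plane. By symmetry, it suffices to prove that $\limsup w_k(z_k)\le w(z_0)$.

Fix $\tau>0$ and put $c=w(z_0)+\tau$. Choose a small $\rho>0$ such that $w\le c-\tau/2$ within distance $4\rho$ of $z_0$. For $\delta\in(0,\rho)$, consider the cylinder
\[
S_k=(t_k-\rho^2,t_k]\times\{|x'-x_k'|<\rho,\ |x_d|<\delta\}.
\]
Set $K=3/\rho^2$, $L=32dK$, and
\[
\psi=c+K\big(|x'-x_k'|^2+t_k-t\big),\qquad\phi(y)=\frac{y^2}2+\frac{|y|^{q+1}}{q+1},\qquad\Psi(y)=y+\varepsilon_kL\phi(y).
\]
For large $k$, we have $1/2\le\Psi'\le2$ on $[-3\delta,3\delta]$. The identity
\[
\Psi(V)=\lambda_kx_d+\varepsilon_k\big(\psi+L\phi(3\delta)\big)
\]
then defines a $C^1$ function $V$ on $\overline{S_k}$ with $|V|\le3\delta$. It satisfies $D_dV\ge1/4$ and
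\begin{equation}\label{Vbound}
\psi\le\varepsilon_k^{-1}(V-\lambda_kx_d)\le\psi+L\phi(3\delta).
\end{equation}
Since $\phi''=1+\beta'$, differentiation gives, where $V\neq0$,
\[
\Psi'(V)\big(\partial_t\beta(V)-\Delta V\big)=\varepsilon_k\Big(L\big(1+\beta'(V)\big)|DV|^2-K\beta'(V)-2(d-1)K\Big)\ge0 .
\]
The set $\{V=0\}$ is a smooth graph, $\beta'(V)$ is integrable, and $\beta(V)$ and $DV$ are continuous. Hence $V$ is a weak supersolution.

Where $t=t_k-\rho^2$ or $|x'-x_k'|=\rho$, we have $\psi\ge c+3>1\ge w_k$. Where $|x_d|=\delta$, Step 1 gives $w_k<c\le\psi$ for large $k$. Thus $v_k<V$ on the parabolic boundary of $S_k$. Lemma \ref{kato} and \eqref{Vbound} yield $w_k(z_k)\le c+L\phi(3\delta)$. Letting $k\to\infty$, then $\delta\to0$, and then $\tau\to0$ proves the claim.

\medskip\noindent{\bf Step 3: conclusion.}
By Step 2, $w(0)=0$. Lemma \ref{hom} gives $|Dw(0)|\le N_0$ and $|w-Dw(0)\cdot x|\le N_0r^{1+\gamma_0}$ in $Q_r$ for $r\le1/2$, with $N_0=N_0(d,q)$. Fix $\theta$ such that $N_0\theta^{\gamma}\le1/2$. By Step 2, the assertion holds for large $k$ with $\tilde p=p_k+\varepsilon_kDw(0)$. This is a contradiction.
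\end{proof}

\subsection{The hodograph transform and proof of Theorem \ref{thm1}}
In the variables $(t,x',y)$, the variable $y$ plays the role of $x_d$, and $D=(D_{x'},D_y)$. Let
\[
\cA(\xi)=\Big(\xi',-\frac{1+|\xi'|^2}{\xi_d}\Big),\qquad\text{so that}\quad D\cA(e_d)=I .
\]

\begin{proposition}\label{c1}
Under the hypotheses of Theorem \ref{thm1}, with $\varepsilon_0$ small, $v$ is differentiable in $x$ in $Q_{7/8}$, and $|Dv-e_d|\le N\varepsilon$ there. The identity $v(t,x',h(t,x',y))=y$ defines a function $h$ on $Q_{3/4}$. For some $\sigma=\sigma(q)\in(0,1)$,
\begin{equation}\label{hholder}
\|h-y\|_{\sC^\sigma(Q_{3/4})}+\|Dh-e_d\|_{\sC^\sigma(Q_{3/4})}\le N\varepsilon,
\end{equation}
and, in distributions,
\begin{equation}\label{hod2}
a(y)h_t=\dv\cA(Dh)\quad\text{in }Q_{3/4}.
\end{equation}
\end{proposition}

\begin{proof}
Fix $r_1=r_1(q)\in(0,1/4)$ such that $Q_{r_1}(z)\subset Q_1$ for all $z\in Q_{15/16}$. Let $z_0\in Q_{15/16}$ be a nodal point. Then $|x_{0d}|\le\varepsilon$, so $r_1^{-1}v(t_0+r_1^{q+1}t,x_0+r_1x)$ is within $2\varepsilon/r_1$ of $x_d$ in $Q_1$. Iterating Lemma \ref{flat} with the scaling $M=r$, we obtain a vector $p(z_0)$ such that
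\begin{equation}\label{exp}
|p(z_0)-e_d|\le N\varepsilon,\qquad|v-p(z_0)\cdot(x-x_0)|\le N\varepsilon r^{1+\gamma}\quad\text{in }Q_r(z_0)\cap Q_1 .
\end{equation}
For $r\ge r_1$ this follows from the hypothesis, so it holds for all $r>0$. In particular, $Dv(z_0)$ exists and equals $p(z_0)$.

Now let $z_1\in Q_{7/8}$ with $v(z_1)\neq0$. By the intermediate value theorem, there is a nodal point $z_0=(t_1,x_1',x_{0d})\in Q_{15/16}$. Put $\rho=|x_{1d}-x_{0d}|\le1$. By \eqref{exp} with $r=2\rho$, we have $\rho/2\le|v|\le2\rho$ in $Q_{r_1\rho}(z_1)$. Rescale with $M=r=\rho$ and apply (F2) with $\ell=p(z_0)\cdot(x-x_0)$. At the point $z_1$, this gives
\begin{equation}\label{off}
|Dv-p(z_0)|\le N\varepsilon|v|^\gamma,\qquad|v_t|+|D^2v|+|Dv_t|\le N\varepsilon|v|^{-q-1}.
\end{equation}
Hence $|Dv-e_d|\le N\varepsilon$ in $Q_{7/8}$. It follows that $h$ is well defined and continuous, that $|h-y|\le\varepsilon$, and that
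\begin{equation}\label{Dh}
Dh=\frac{(-D_{x'}v,1)}{D_dv},\qquad h_t=-\frac{v_t}{D_dv}\quad(\text{the latter for }y\ne0).
\end{equation}

Let $z_0$ and $\tilde z_0$ be nodal points in $Q_{7/8}$ with $\tilde t_0\le t_0$. Put $r=|x_0'-\tilde x_0'|+|t_0-\tilde t_0|^{1/(q+1)}$. Evaluating \eqref{exp} at $\tilde z_0$ gives $|x_{0d}-\tilde x_{0d}|\le N\varepsilon r$. Next compare the expansions at $z_0$ and $\tilde z_0$ on $\{\tilde t_0\}\times B_{r/24}(\tilde x_0)$. This gives $|p(z_0)-p(\tilde z_0)|\le N\varepsilon r^\gamma$. Together with \eqref{off} and \eqref{Dh}, these bounds verify the hypotheses of Lemma \ref{glue} for $h-y$ and $Dh$, with $K=N\varepsilon$. This proves \eqref{hholder}.

For $y\ne0$, the function $h$ is smooth, and the chain rule gives
\[
D_yh\,\partial_t\beta(v)=-a(y)h_t,\qquad D_yh\,\Delta v=-\Delta_{x'}h+D_y\Big(\frac{1+|D_{x'}h|^2}{D_yh}\Big).
\]
So \eqref{hod2}, which is \eqref{hod}, holds off the plane. Test it with $\varphi\chi(y/\delta)$, where $\chi$ is even, vanishes near $0$, and equals $1$ outside $(-1,1)$. The term containing $\chi'$ tends to zero as $\delta\to0$, because $Dh$ is continuous and $\chi'$ is odd. Since $a$ is integrable, \eqref{hod2} follows.
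\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
We take $\varepsilon_0$ so small that $D\cA$ is uniformly elliptic on the convex hull of the range of $Dh$.

\medskip\noindent{\bf Step 1: tangential derivatives.}
We prove the following by induction on $n\ge0$. For every $r<3/4$ and every tangential derivative $f$ of $h-y$ of order at most $n$, both $f$ and $Df$ are H\"older continuous in $Q_r$, with norms at most $N\varepsilon$. The exponent and the constant may depend on $n$ and $r$. The case $n=0$ is \eqref{hholder}.

Assume the statement for $n$, and let $f$ have order $n$. Let $\mathbf e$ be the negative time direction or one of $e_1,\dots,e_{d-1}$. For small $s>0$, write $\delta_sf=f(\cdot+s\mathbf e)-f$. We claim that
\begin{equation}\label{diff}
a(y)(\delta_sf)_t=\dv\big(A_sD\delta_sf+F_s\big),\qquad\|A_s\|_{\sC^\sigma}\le N,\quad\|F_s\|_{\sC^\sigma}\le N\varepsilon s,
\end{equation}
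where $A_s$ is uniformly elliptic and $\sigma$ does not depend on $s$.

If $n=0$, take $A_s=\int_0^1D\cA(Dh+\lambda\,\delta_sDh)\,d\lambda$ and $F_s=0$. If $n\ge1$, differentiating \eqref{hod2} gives $af_t=\dv(ADf+F)$ with $A=D\cA(Dh)$. Here $F$ is a sum of products of derivatives of $\cA$ at $Dh$ and at least two tangential derivatives of $Dh$ of orders between $1$ and $n-1$. By the induction hypothesis, the first tangential derivatives of $A$ and $F$ have H\"older norms at most $N\varepsilon$. Thus \eqref{diff} holds with $A_s=A$ and $F_s=(\delta_sA)Df(\cdot+s\mathbf e)+\delta_sF$.

Suppose that $|\delta_sf|\le N\varepsilon s^\kappa$ for some $\kappa\in(0,1]$. This is true for a small $\kappa$ by the induction hypothesis. On a slightly smaller cylinder, Proposition \ref{schauder} gives
\begin{equation}\label{gain}
\|\delta_sf\|_{\sC^{\sigma'}}+\|D\delta_sf\|_{\sC^{\sigma'}}\le N\varepsilon s^\kappa,
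\end{equation}
with $\sigma'$ independent of $\kappa$. In particular, $|\delta_{2s}f-2\delta_sf|=|\delta_s\delta_sf|\le N\varepsilon s^{\kappa+\sigma'}$. Decreasing $\sigma'$ slightly, we may assume $\kappa+\sigma'\ne1$. Summing over dyadic multiples of $s$, as in \cite[Lemma 5.6]{CC}, we get $|\delta_sf|\le N\varepsilon s^{\min\{\kappa+\sigma',1\}}$ on a smaller cylinder. After finitely many repetitions, \eqref{gain} holds with $\kappa=1$. Dividing by $s$ and letting $s\to0$ completes the induction.

In particular, $h\in C^1(Q_{5/8})$. Assertions (i) and (ii) follow, with $g=h(\cdot,\cdot,0)$.

\medskip\noindent{\bf Step 2: the normal variable.}
Let $U=(1+|D_{x'}h|^2)/D_yh$, which is close to $1$. Equation \eqref{hod} reads
\begin{equation}\label{sys}
D_yU=\Delta_{x'}h-a(y)h_t,\qquad D_yh=\frac{1+|D_{x'}h|^2}{U}.
\end{equation}
Let $X^s$ be the class of functions on $Q_{5/8}$ all of whose tangential derivatives are bounded in $\sC^s$ as functions of $y$, uniformly in $(t,x')$. This class is stable under products and smooth compositions. By Step 1, $h\in X^1$ and $U(\cdot,\cdot,0)$ is smooth.

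Suppose that $h\in X^s$ with $s\ge1$. Integrating the first equation in \eqref{sys} gives $U\in X^{\min\{s,q\}}$. For $q\le1$, this uses that $\int_0^ya\,f\,dy$ belongs to $\sC^q$ when $f$ is bounded. For $q>1$, it uses that $a\in\sC^{q-1}$. The second equation then gives $h\in X^{1+\min\{s,q\}}$. After finitely many steps $h\in X^{1+q}$, and hence $h\in\sC^{1+q}(Q_{5/8})$. If $q$ is an odd integer, then $a$ is a polynomial and the iteration continues indefinitely. The inverse function theorem gives (iii).
\end{proof}

\subsection{Proofs of Theorem \ref{thm2} and Corollary \ref{cor}}
We first show that regular points are stable.

\begin{lemma}\label{stab}
Let $v$ be $C^1$ near $z_0$, with $v(z_0)=0$ and $Dv(z_0)\ne0$. Let weak solutions $v_k$ converge to $v$ uniformly near $z_0$. Then there are an arbitrarily small neighborhood $W$ of $z_0$ and $c>0$ such that the following holds for large $k$. The nodal set of $v_k$ in $W$ is a $C^\infty$ hypersurface consisting of regular points, and its flux measure is at least $c$.
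\end{lemma}

\begin{proof}
By the invariances of \eqref{eq}, we may assume that $z_0=0$ and $Dv(0)=e_d$. As $r\to0$, the functions $r^{-1}v(r^{q+1}t,rx)$ converge to $x_d$ uniformly on $(-1,1)\times B_1$. So for a fixed small $r$ and all large $k$, the rescaled $v_k$ are within $\varepsilon_0$ of $x_d$ on this set. Apply Theorem \ref{thm1} in $Q_1((s,0))$ for $s\in[0,1)$, and use \eqref{mureg}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Suppose that there are nodal points $(t_j,t_j^{k_2}\xi_j)$ that are not regular, with $t_j\to\infty$ and $\xi_j\to\xi\in K$. Then $\Phi(\xi)=0$. The solutions $t_j^{mk_1}v(t_jt,t_j^{k_2}x)$ converge to $t^{-mk_1}\Phi(t^{-k_2}x)$ uniformly near $(1,\xi)$. This contradicts Lemma \ref{stab}.
\end{proof}

For Theorem \ref{thm2} we use two-sided cylinders with a different scaling. Put
\[
b=q+2,\qquad\omega=2+b(q-1)=q(q+1),\qquad P_r(z_0)=(t_0-r^\omega,t_0+r^\omega)\times B_r(x_0).
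\]
By \eqref{scal}, the map $v\mapsto r^{-b}v(r^\omega t,rx)$ preserves the equation. The measures $\mu$ and $|u_t|\,dz$ both scale by the factor $r^{d+bq}$. Note that
\begin{equation}\label{vol}
r^{d+bq}=Nr^q|P_r| .
\end{equation}
Testing the definition of $\mu$ with a cutoff function shows that
\begin{equation}\label{upper}
|v|\le r^b\ \text{ in }P_r(z)\quad\Longrightarrow\quad\mu(P_{r/2}(z))\le Nr^{d+bq}.
\end{equation}

\begin{lemma}\label{por}
For each $\theta\in(0,1)$ there is $c=c(d,q,\theta)>0$ with the following property. If $v$ is a strong solution in $P_1(0)$ with $v(0)=0$, $|v|\le1$, and $\sup_{P_\theta(0)}|v|\ge\theta^b$, then
\[
\int_{P_1(0)}|u_t|\,dz+\mu(\Gamma\cap P_1(0))\ge c .
\]
\end{lemma}

\begin{proof}
Suppose that the left-hand side tends to zero along a sequence $v_k$. By (F1), a subsequence converges locally uniformly to a function $v$. This limit is independent of $t$ and hence harmonic in $B_1$. Moreover, $v(0)=0$ and $v\not\equiv0$.

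Choose $x_1\in B_{1/4}$ with $v(x_1)\ne0$. The largest ball centered at $x_1$ on which $v\ne0$ has a zero $x_0\in B_{1/2}$ of $v$ on its boundary. By Hopf's lemma, $Dv(x_0)\ne0$. Lemma \ref{stab} at the point $(0,x_0)$ bounds the flux through the regular set of $v_k$ from below, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Lemma \ref{stab} with $v_k=v$ shows that $\Gamma$ is a $C^\infty$ hypersurface. By Lemma \ref{strong}, $v$ is strong for every $m$. Since $\mu$ is a Radon measure supported in the nodal set, it suffices to prove that $\mu(K)=0$ for each compact $K\subset\{v=0\}\setminus\Gamma$.

By \eqref{scal}, we may assume that $|v|\le1$ near $K$. Let $W\Subset\cO$ be any open neighborhood of $K$ on which $|v|\le1$. We claim that
\begin{equation}\label{cover}
\mu(K)\le N\Big(\int_W|u_t|\,dz+\mu(W\setminus K)\Big).
\end{equation}
Put $\Lambda=\max\{2,2^{1/\omega}\}$ and $\theta=1/(2\Lambda)$. Inequality \eqref{cover} is invariant under \eqref{scal} with $M=1$. We may therefore assume that $P_{1/\theta}(z)\subset W$ for all $z\in K$.

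We use a Vitali selection. Any family of cylinders $P_r(z)\subset W$ with radii in $\{\theta^j:j\ge0\}$ has a disjoint subfamily $\{P_{r_i}(z_i)\}$ such that the cylinders $P_{\Lambda r_i}(z_i)$ cover all the centers. It is obtained by choosing maximal disjoint families in order of decreasing radius.

Let $K_\infty$ be the set of $z\in K$ such that $|v|\le\theta^{jb}$ in $P_{\theta^j}(z)$ for all $j\ge0$. Fix $r=\theta^j$ with $j\geq1$, and apply the selection to the cylinders $P_r(z)$, $z\in K_\infty$. By \eqref{upper} at the radius $r/\theta$ and \eqref{vol},
\[
\mu(K_\infty)\le\sum_i\mu(P_{\Lambda r}(z_i))\le Nr^q\sum_i|P_r(z_i)|\le Nr^q|W| .
\]
Letting $j\to\infty$ gives $\mu(K_\infty)=0$.

For $z\in K\setminus K_\infty$, let $j\ge0$ be the first index for which $\sup_{P_{\theta^{j+1}}(z)}|v|>\theta^{(j+1)b}$, and put $r=r(z)=\theta^j$. Then $|v|\le r^b$ in $P_r(z)$ and $|v|\le(r/\theta)^b$ in $P_{r/\theta}(z)$. For small $j$, these bounds use $|v|\le1$ in $W$. By \eqref{upper} and Lemma \ref{por}, rescaled,
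\[
\mu(P_{\Lambda r}(z))\le Nr^{d+bq}\le N\Big(\int_{P_r(z)}|u_t|\,dz+\mu(\Gamma\cap P_r(z))\Big).
\]
We sum this over the disjoint subfamily selected from the cylinders $P_{r(z)}(z)$. Since $\Gamma\cap K=\emptyset$, we obtain \eqref{cover}.

Now let $W$ decrease to $K$. Then $\mu(W\setminus K)\to0$. Also $\int_W|u_t|\,dz\to\int_K|u_t|\,dz=0$, because $u_t=0$ a.e.\ on $\{u=0\}$. Hence $\mu(K)=0$.

It follows that $\mu=0$ in $\cO\setminus\overline\Gamma$, which means that $v^+$ and $v^-$ are weak solutions there. Finally, let $m<1$, and let $(t_0,x_0)\notin\overline\Gamma$ be a nodal point. Applying (F3) to $v^+$ and to $v^-$ shows that $v(t_0,\cdot)$ vanishes near $x_0$. This completes the proof.
\end{proof}

\end{document}
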